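\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{defn}[subsubsection]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\m}{\mathfrak m}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Ga}{\mathbb G_a}

\begin{document}

\title[Reynolds operators in positive characteristic]{Reynolds operators \& local cohomology for rings of invariants in positive characteristic}
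\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group over an algebraically closed field $K$ of characteristic $p>0$, and suppose that $G^0$ is not a torus. Let $X$ be a $G$-module whose non-stable points form a set of codimension at least two. We prove that every $K[X]^G$-linear map $K[X]\to K[X]^G$ is zero. In particular, $K[X]^G$ is not a pure subring of $K[X]$. Non-purity was known for the classical representations of the classical groups. We also prove a vanishing theorem for local cohomology supported in the nullcone, and deduce that Reynolds operators in characteristic zero have unbounded denominators.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{hr}, Hochster and Roberts proved that the ring of invariants $R=S^G$ of a linearly reductive group acting on a polynomial ring $S=K[X]$ is Cohen--Macaulay. The only property of the action that they use is that $R$ is a direct summand, hence a pure subring, of $S$. In characteristic $p>0$ a connected linearly reductive group is a torus (cf.\ \cite{na}). Nevertheless, many rings of invariants remain Cohen--Macaulay. For $SL_n(K)$ acting on vectors and covectors, Lakshmibai and Shukla \cite{ls} prove this by standard monomial theory and a toric degeneration; Hashimoto \cite{ha} proves it whenever $S$ has a good filtration. One would like to know whether such methods are really needed, or whether $R$ may still be a direct summand of $S$. A splitting need not be $G$-equivariant, so the failure of complete reducibility does not settle the matter.

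Hochster, Jeffries, Pandey and Singh \cite{hjps} answered this question for the determinantal, Pfaffian, symmetric determinantal and Pl\"ucker rings. In these four families, if $R\subseteq S$ is pure, then $R$ is regular or $G$ is linearly reductive. Their proof studies the nullcone of each family, establishes the Cohen--Macaulayness of its components, and applies the vanishing theorem of Peskine and Szpiro \cite{ps}. See \cite{bms} for further work on classical nullcones. For a general representation no such description of the nullcone is available.

In this paper we answer the question for all reductive groups, and for all representations except the very small ones. Let $K$ be algebraically closed of characteristic $p>0$. Call a point \emph{stable} if its orbit is closed and its stabilizer is finite, and \emph{principal} if moreover its stabilizer is trivial as a scheme. Write $X^s$ and $X^{pr}$ for the sets of such points. Let $d=\dim R$, and let $\m$ be the ideal of $R$ spanned by the homogeneous invariants of positive degree.

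\begin{thmA}
Let $G$ be reductive, and let $X$ be a $G$-module such that $X\setminus X^s$ has codimension at least $2$. The following are equivalent.
\begin{enumerate}
\item There is a non-zero $R$-linear map $S\to R$.
\item $H^d_{\m}(S)\neq0$.
\item $G^0$ is a torus.
\end{enumerate}
\end{thmA}

\begin{thmB}
Let $G$ be reductive, and let $X$ be a $G$-module such that $X\setminus X^{pr}$ has codimension at least $2$. Then $R$ is a pure subring of $S$ if and only if $G$ is linearly reductive.
\end{thmB}

\begin{thmC}
Let $G$ be reductive with $G^0$ not a torus, and let $X$ be a $G$-module such that $X\setminus X^{pr}$ has codimension at least $k\ge2$. Then $H^i_{\m}(S)=0$ for all $i>d-k+1$.
\end{thmC}

In characteristic $0$ one always has $H^d_\m(S)\ne0$. The bound in Theorem C is attained for $SL_2(K)$ acting on vectors. The main implication in Theorem A is proved for arbitrary normal affine $G$-varieties (cf.\ Theorem \ref{main}), and the proof has the following steps.

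\medskip
$\bullet$\quad We show that $K[G]$ has no non-zero finite-dimensional quotient as a module for a subgroup $\Ga\subseteq G$ (cf.\ Lemma \ref{noquot}). This is the only place where $p>0$ is used.

$\bullet$\quad We convert an arbitrary $R$-linear map $S\to R$ into a $G$-\emph{equivariant} $S$-linear map $B\to S$, where $B$ is the coordinate ring of the closure of the graph of the action (cf.\ Lemma \ref{lift}).

$\bullet$\quad Over $X^s$, the ring $S\otimes K[G]$ is finite over $B$. Using this we pass to a map defined on $S\otimes K[G]$, and the hypothesis on the codimension shows that it has no poles (cf.\ Proposition \ref{Phi}).

$\bullet$\quad A Taylor expansion of this map at a point fixed by $\Ga$ gives a finite-dimensional quotient of $K[G]$. So the original map was zero.

\medskip
The hypothesis of Theorem A follows from a count of weights. We thus obtain (cf.\ \S\ref{appl}):

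\medskip
$\bullet$\quad For $G$ simple of rank $r$, the inclusion $R\subseteq S$ is not pure as soon as $X$ has at least $r(\dim G+3)$ non-zero weights, counted with multiplicity.

$\bullet$\quad The ring of \cite{ls} is not pure in $S$, in any positive characteristic. Nor are the rings of matrix invariants, matrix semi-invariants and invariants of binary forms, outside a few small cases.

$\bullet$\quad For a representation over $\ZZ$ satisfying the weight condition, the Reynolds operator has unbounded denominators at \emph{every} prime.

$\bullet$\quad An irreducible complex representation of a simple group has a pure ring of invariants modulo infinitely many primes if and only if its ring of invariants is a polynomial ring.

\medskip
For finite groups, Theorem B is known; see Broer \cite{br} and Yasuda \cite{ya}. We use the familiar trace argument from that case to treat $G/G^0$. Lemma \ref{noquot} is a variant of Sullivan's theorem \cite{su} on the non-existence of invariant integrals. Comparing modules over $R$ with equivariant modules over $S$ outside a set of codimension two is a standard device (cf.\ \cite{sc,sv}). Our results do not cover the representations whose non-stable locus has codimension at most one. Both purity and non-purity occur there, as \cite{hjps} shows. We also leave open whether $R$ can be a pure subring of some regular ring other than $S$.

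Here is the plan of the paper. In \S\ref{prelim} we collect the facts we need on quotients and on pure and solid algebras. In \S\ref{regular} we prove two lemmas on the regular representation. Theorems A, B and C are proved in \S\ref{nonex}, \S\ref{purity} and \S\ref{local} respectively. The applications are in \S\ref{appl}.

\section{Preliminaries}\label{prelim}

Unless we say otherwise, $K$ is algebraically closed of characteristic $p>0$, and $G$ is a reductive algebraic group over $K$, not necessarily connected. All modules for algebraic groups are rational. Unadorned tensor products are over $K$.

\subsection{Quotients and stable points}\label{git}

Let $X=\Spec S$ be an irreducible affine $G$-variety. Put $R=S^G$ and $Y=\Spec R$, and let $\pi:X\to Y$ be the quotient map. We use the following facts, valid in every characteristic (cf.\ \cite{mfk}, Chapters 0--2 and their appendices, and \cite{se}).

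\begin{enumerate}
\item[(Q1)] $R$ is finitely generated, and $(S\otimes E)^G$ is a finite $R$-module for each finite-dimensional $G$-module $E$. The map $\pi$ is surjective, and $R$ separates disjoint closed $G$-stable subsets of $X$.
\item[(Q2)] $X^s=\pi^{-1}(Y^s)$ for an open set $Y^s\subseteq Y$. The action on $X^s$ is proper, that is, $(x,g)\mapsto(x,gx)$ is a proper morphism $X^s\times G\to X^s\times X^s$.
\item[(Q3)] $X^{pr}=\pi^{-1}(Y^{pr})$ for an open set $Y^{pr}\subseteq Y$, and $X^{pr}\to Y^{pr}$ is a principal $G$-bundle.
\item[(Q4)] A point $x$ is not stable if and only if $\lim_{t\to0}\lambda(t)x$ exists for some non-trivial one-parameter subgroup $\lambda$. If $X$ is a $G$-module, then $x\in\pi^{-1}\pi(0)$ if and only if some such limit is $0$.
\end{enumerate}

The ring $S^{G^0}$ is finite over $R$. A point that is stable (resp.\ principal) for $G$ is so for $G^0$.

\begin{lem}\label{codim}
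If $Z\subseteq Y$ is closed, then $\codim_YZ\ge\codim_X\pi^{-1}(Z)$.
\end{lem}

\begin{proof}
Let $\mathfrak p$ be a generic point of $Z$, of height $h$. Choose $h$ elements of $R$ forming a system of parameters of $R_{\mathfrak p}$. As $\pi$ is surjective, they generate a proper ideal of $S\otimes_RR_{\mathfrak p}$. A minimal prime of this ideal lies over $\mathfrak p$ and has height at most $h$.
\end{proof}

\begin{lem}\label{field}
If $X^s\ne\emptyset$, then $K(X)^G$ is the field of fractions of $R$.
\end{lem}

\begin{proof}
Let $\varphi\in K(X)^G$. The ideal $\{s\in S\mid s\varphi\in S\}$ is non-zero and $G$-stable, so its zero set misses some stable orbit. By (Q1), some non-zero $r\in R$ vanishes on this zero set. Then $r^N\varphi\in S^G$ for large $N$.
\end{proof}

\subsection{Pure and solid algebras}

\begin{defn}
Let $R\subseteq S$ be rings, with $R$ a domain. The inclusion is \emph{pure} if $M\to M\otimes_RS$ is injective for every $R$-module $M$. Following Hochster \cite{ho}, we call $S$ \emph{solid} over $R$ if $\Hom_R(S,R)\neq0$.
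\end{defn}

A direct summand is pure. The next two lemmas are standard (cf.\ \cite{ho}).

\begin{lem}\label{finite}
Let $R'\subseteq R$ be a finite extension of Noetherian domains, and let $R\subseteq S$. Then $S$ is solid over $R'$ if and only if it is solid over $R$.
\end{lem}

\begin{proof}
We have $\Hom_{R'}(S,R')=\Hom_R(S,\Hom_{R'}(R,R'))$. The $R$-module $\Hom_{R'}(R,R')$ is finite and torsion-free of rank one. Hence it embeds in $R$ and contains a copy of $R$.
\end{proof}

\begin{lem}\label{solid}
Let $R$ be a finitely generated positively graded domain of dimension $d$, with $R_0=K$ and $\m=R_+$. Let $S\supseteq R$ be a graded $R$-algebra. Then $S$ is solid over $R$ if and only if $H^d_\m(S)\neq0$. These conditions hold if $R\subseteq S$ is pure.
\end{lem}

\begin{proof}
The functor $H^d_\m$ is right exact, and $H^d_\m(I)\ne0$ for each non-zero ideal $I$ of $R$. So a non-zero map $S\to R$ forces $H^d_\m(S)\ne0$.

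Conversely, let $P\subseteq R$ be a graded Noether normalization. Then $H^d_\m(S)=H^d_{P_+}(P)\otimes_PS$. A non-zero homogeneous linear form on this space gives a non-zero $P$-linear map from $S$ to the graded dual of $H^d_{P_+}(P)$, which is a shift of $P$. Now apply Lemma \ref{finite}.

Finally, purity makes $H^d_\m(R)\to H^d_\m(R)\otimes_RS=H^d_\m(S)$ injective.
\end{proof}

\section{The regular representation}\label{regular}

In this section $G$ is connected, and acts on $K[G]$ by right translations. We write $H_r$ for the $r$-th Frobenius kernel of an algebraic group $H$.

\subsection{Finite-dimensional quotients}\label{kernels}

The module $K[G]$ is injective over every finite subgroup scheme of $G$, and so is its tensor product with any module for that subgroup scheme. Over a finite group scheme, an injective module is a direct sum of finite-dimensional projective modules. For these facts see \cite{ja}, Part I, Chapters 3--5 and 8.

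\begin{lem}\label{noquot}
Let $U\subseteq G$ be a closed subgroup isomorphic to $\Ga$, and let $M$ be a finite-dimensional $U$-module. Then $\Hom_U(K[G],M)=0$.
\end{lem}

\begin{proof}
Put $I=K[G]\otimes M^*$. We must show that every $U$-invariant linear form $\ell$ on $I$ is zero. For $v\in I$ and $t\in U$, write $t\cdot v=\sum_{i\ge0}t^i\,\partial_iv$. For each $v$ this sum is finite.

The algebra of distributions of $U_r$ is
\[
A_r=\bigoplus_{i<p^r}K\partial_i\cong K[u_0,\dots,u_{r-1}]/(u_0^p,\dots,u_{r-1}^p),\qquad u_j=\partial_{p^j}.
\]
It is local. Its maximal ideal $A_r^+$ is spanned by the $\partial_i$ with $i>0$, and its socle is spanned by $\partial_{p^r-1}$. Since $I$ is projective over $U_r$, it is a free $A_r$-module. Hence the kernel of $\partial_{p^r-1}$ on $I$ is $A_r^+I$.

Given $v\in I$, choose $r$ so large that $\partial_{p^r-1}v=0$. Then $v\in A_r^+I$. Invariance of $\ell$ means that $\ell\circ\partial_i=0$ for all $i>0$. Therefore $\ell(v)=0$.
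\end{proof}

\subsection{Extensions}

Write $K[G]$ as the union of an increasing sequence $E_1\subseteq E_2\subseteq\cdots$ of finite-dimensional submodules. The following lemma is needed only in \S\ref{local}.

\begin{lem}\label{prozero}
Suppose that $G$ is not a torus. Let $M$ be a finite-dimensional $G$-module, and let $j\ge0$. For each $a$ there is $b\ge a$ such that the restriction map
\[
\Ext^j_G(E_b,M)\longrightarrow\Ext^j_G(E_a,M)
\]
is zero.
\end{lem}

\begin{proof}
Let $j=0$. The inverse limit of the spaces $\Hom_G(E_b,M)$ is $\Hom_G(K[G],M)$. It is zero by Lemma \ref{noquot}, applied to a root subgroup. The spaces are finite-dimensional, so for large $b$ the image in $\Hom_G(E_a,M)$ of the $b$-th space equals the image of the limit.

Let $j>0$. The space $\Ext^j_G(E_a,M)$ is finite-dimensional, and restriction identifies it with $\varprojlim_r\Ext^j_{G_r}(E_a,M)$ (cf.\ \cite{ja}, II.4.7, II.4.10 and II.4.12). Hence it injects into $\Ext^j_{G_r}(E_a,M)$ for some $r$. By \S\ref{kernels}, $E_a$ lies in a finite-dimensional projective $G_r$-submodule $Q$ of $K[G]$. Choose $b$ with $Q\subseteq E_b$. The map $\Ext^j_{G_r}(E_b,M)\to\Ext^j_{G_r}(E_a,M)$ factors through $\Ext^j_{G_r}(Q,M)=0$, which proves the lemma.
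\end{proof}

\section{Non-existence of Reynolds operators}\label{nonex}

Let $X=\Spec S$ be a normal irreducible affine $G$-variety such that $X\setminus X^s$ has codimension at least $2$, and put $R=S^G$. In \S\ref{graph} and \S\ref{ext} we suppose that $G$ is connected and that $\rho:S\to R$ is a non-zero $R$-linear map. No equivariance is assumed of $\rho$.

\subsection{The algebra $B$}\label{graph}

Let $C=K[X\times G]=S\otimes K[G]$. This is a domain. Define $\alpha,\beta:S\to C$ by
\[
\alpha(s)(x,g)=s(x),\qquad\beta(s)(x,g)=s(gx).
\]
These maps agree on $R$. Let $B$ be the subalgebra of $C$ generated by $\alpha(S)$ and $\beta(S)$. We regard $B$ and $C$ as $S$-modules through $\alpha$.

There are two commuting actions of $G$ on $X\times G$:
\[
\text{(I)}\quad h\cdot(x,g)=(hx,gh^{-1}),\qquad\qquad
\text{(II)}\quad h\cdot(x,g)=(x,hg).
\]
For (I), the map $\alpha$ is equivariant and $\beta(S)$ is the ring of invariants. For (II), the roles of $\alpha$ and $\beta$ are exchanged. So both actions preserve $B$. \emph{Equivariant} will always refer to (I).

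\begin{lem}\label{lift}
There is an equivariant $S$-linear map $\tilde\rho:B\to S$ such that $\tilde\rho(\alpha(a)\beta(b))=a\,\rho(b)$ for all $a,b\in S$.
\end{lem}

\begin{proof}
We only have to see that $\tilde\rho$ is well defined; equivariance then holds because $\rho(b)$ is invariant. Put $L=K(X)$ and $F=L^G$. By Artin's lemma on fixed fields, the map
\[
L\otimes_FL\longrightarrow\{\text{functions }G\to L\},\qquad a\otimes b\longmapsto\bigl(g\mapsto a\cdot(b\circ g)\bigr)
\]
is injective. So $\sum\alpha(a_i)\beta(b_i)=0$ implies that $\sum a_i\otimes b_i=0$ in $L\otimes_FL$. By Lemma \ref{field}, $F$ is the field of fractions of $R$. Hence $\rho$ extends to an $F$-linear form on $S\otimes_RF$, and then to one on $L$. Applying this form to the second factor gives $\sum a_i\rho(b_i)=0$.
\end{proof}

\subsection{Passage from $B$ to $C$}\label{ext}

By (Q2), we may write $X^s=X_{f_1}\cup\dots\cup X_{f_l}$ with non-zero $f_i\in R$. Since $S$ is normal and $X\setminus X^s$ has codimension at least $2$,
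\begin{equation*}
S=S_{f_1}\cap\dots\cap S_{f_l}.\tag{$*$}
\end{equation*}
The morphism $X_{f_i}\times G\to X_{f_i}\times X_{f_i}$ is proper and affine, hence finite. So $C_{f_i}$ is a finite $B_{f_i}$-module. Choose a finite-dimensional subspace $W\subseteq C$ which is stable under (I) and (II), and which generates $C_{f_i}$ over $B_{f_i}$ for every $i$. Put $C'=BW$. Then
\begin{equation*}
C'_{f_i}=C_{f_i},\qquad1\le i\le l.\tag{$**$}
\end{equation*}
The module $\Hom_B(C',B)$ embeds in $B\otimes W^*$, so it is a rational module for both actions.

\begin{lem}\label{tau}
There exists $\tau\in\Hom_B(C',B)$ such that $\tilde\rho\circ\tau\neq0$.
\end{lem}

\begin{proof}
Let $J\subseteq B$ be the sum of the images of all the elements of $\Hom_B(C',B)$. This ideal is non-zero, because $C'$ is a non-zero finite torsion-free module over the domain $B$. It is stable under (II). So its zero set in $X\times G$ has the form $Z\times G$ with $Z\subsetneq X$ closed. Choose a non-zero $s\in S$ vanishing on $Z$.

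The extension $B_{f_1}\subseteq C_{f_1}$ is finite, so $\Spec C_{f_1}\to\Spec B_{f_1}$ is onto. Hence $\alpha(s)$ lies in the radical of $JB_{f_1}$. Thus $\alpha(a)\in J$ for $a=(sf_1)^N$ and $N$ large. If $\rho(b)\ne0$, then $\alpha(a)\beta(b)$ is an element of $J$ whose image under $\tilde\rho$ is $a\rho(b)\ne0$. So $\tilde\rho(J)\neq0$, as required.
\end{proof}

\begin{prop}\label{Phi}
There exist a finite-dimensional $G$-module $E$ and a non-zero $G$-homomorphism $\Phi:E\otimes K[G]\to S$.
\end{prop}

\begin{proof}
Take $\tau$ as in Lemma \ref{tau}, and let $E\subseteq\Hom_B(C',B)$ be the span of its translates under (I). Then $E$ is finite-dimensional, and
\[
E\otimes C'\longrightarrow S,\qquad\sigma\otimes c\longmapsto\tilde\rho(\sigma(c))
\]
is non-zero, $S$-linear and equivariant. By $(**)$, it extends uniquely to an $S$-linear map $E\otimes C\to K(X)$, whose values lie in every $S_{f_i}$. By $(*)$, its values lie in $S$. By uniqueness, the extension is equivariant. Since $K[G]$ generates $C$ over $S$, the restriction to $E\otimes K[G]$ is non-zero.
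\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $G$ be a reductive group in characteristic $p>0$. Let $X=\Spec S$ be a normal irreducible affine $G$-variety such that $X\setminus X^s$ has codimension at least $2$. Suppose that some point of $X$ is fixed by a closed subgroup $U\cong\Ga$ of $G$. Then
\[
\Hom_{S^G}(S,S^G)=0.
\]
\end{thm}

\begin{proof}
By Lemma \ref{finite}, we may replace $G$ by $G^0$. Suppose that there is a non-zero $S^G$-linear map $S\to S^G$, and take $\Phi$ as in Proposition \ref{Phi}. Let $\mathfrak n$ be the maximal ideal of a point fixed by $U$. As $S$ is a Noetherian domain, $\bigcap_N\mathfrak n^N=0$. So for some $N$ the composite of $\Phi$ with $S\to S/\mathfrak n^N$ is non-zero. This gives a non-zero $U$-homomorphism
\[
K[G]\longrightarrow E^*\otimes S/\mathfrak n^N.
\]
Its target is finite-dimensional, contradicting Lemma \ref{noquot}.
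\end{proof}

\begin{proof}[Proof of Theorem A]
Conditions (1) and (2) are equivalent by Lemma \ref{solid}. If $G^0$ is not a torus, then a root subgroup fixes $0\in X$, and (1) fails by Theorem \ref{main}. If $G^0$ is a torus, then $S^{G^0}$ is a direct summand of $S$, and (1) holds by Lemma \ref{finite}.
\end{proof}

\begin{cor}\label{notpure}
Let $X$ be a $G$-module such that $X\setminus X^s$ has codimension at least $2$, and suppose that $G^0$ is not a torus. Then $R\subseteq S$ is not pure. For every homogeneous system of parameters $f_1,\dots,f_d$ of $R$, there is $t$ such that
\[
(f_1\cdots f_d)^t\in(f_1^{t+1},\dots,f_d^{t+1})S.
\]
\end{cor}

\begin{proof}
By Theorem A we have $H^d_\m(S)=0$. The first assertion now follows from Lemma \ref{solid}. The second says that the \v Cech class of $1/(f_1\cdots f_d)$ in $H^d_\m(S)$ vanishes.
\end{proof}

\section{Purity}\label{purity}

\subsection{Proof of Theorem B}

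If $G$ is linearly reductive, the Reynolds operator splits $R\subseteq S$. Conversely, suppose that $R\subseteq S$ is pure. Since $X^{pr}\subseteq X^s$, Corollary \ref{notpure} shows that $G^0$ is a torus. It remains to prove that $p$ does not divide the order of $\Gamma=G/G^0$.

Put $A=S^{G^0}$. This is a normal graded domain, finite over $R=A^\Gamma$. The extension $R\subseteq A$ is pure and finite, so it splits. The points of $\Spec A$ lying over $Y^{pr}$ are the $G^0$-orbits in $X^{pr}$, and $\Gamma$ permutes them freely. Hence $\Spec A\to Y$ is \'etale over $Y^{pr}$. By Lemma \ref{codim}, the complement of $Y^{pr}$ has codimension at least $2$.

Let $\Tr=\sum_{\gamma\in\Gamma}\gamma$. The map
\[
A\longrightarrow\Hom_R(A,R),\qquad a\longmapsto\Tr(a\,\cdot\,)
\]
is a map of reflexive $R$-modules and an isomorphism over $Y^{pr}$. So it is an isomorphism. A splitting therefore gives $a\in A$ with $\Tr(a)=1$. Evaluating at the origin, we get $|\Gamma|\,a(0)=1$. Thus $p\nmid|\Gamma|$, and $G$ is linearly reductive.\qed

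\begin{rem}
Non-purity passes from a direct summand $X_1$ of a $G$-module $X$ to $X$ itself. Indeed, $K[X_1]^G$ is a direct summand of $K[X]^G$. So if $K[X]^G\subseteq K[X]$ is pure, then $K[X_1]^G$ is pure in $K[X]$, and hence in $K[X_1]$. It therefore suffices to verify the hypothesis of Corollary \ref{notpure} for the image of $G$ acting on one summand.
\end{rem}

\section{Local cohomology supported in the nullcone}\label{local}

In this section we prove Theorem C. Replacing $G$ by $G^0$ changes neither $d$ nor the radical of $\m S$, and can only enlarge $X^{pr}$. So let $G$ be connected and not a torus, and let $X$ be a $G$-module such that $X\setminus X^{pr}$ has codimension at least $k\ge2$.

\subsection{Duality for modules of covariants}

For a finite-dimensional $G$-module $E$, put $M(E)=(S\otimes E)^G$. This is a finite graded $R$-module.

\begin{prop}\label{dual}
There are finite-dimensional $G$-modules $L_e$, $e\in\ZZ$, with isomorphisms
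\[
\bigl(H^{d-j}_\m(M(E))_{-e}\bigr)^*\cong\Ext^j_G(E,L_e),\qquad0\le j\le k-2,
\]
which are natural in the finite-dimensional $G$-module $E$.
\end{prop}

\begin{proof}
Let $P\subseteq R$ be a graded Noether normalization, with graded canonical module $\omega_P$. Put $D=\mathbf R\!\Hom_P(R,\omega_P)$. By graded local duality over $P$ (cf.\ \cite{bh}, \S3.6), the graded dual of $H^{d-j}_\m(M(E))$ is $\Ext^j_R(M(E),D)$.

The dualizing complex $D$ is represented by a complex of injectives whose term in degree $h$ is the sum of the injective hulls of the $R/\mathfrak p$ with $\mathfrak p$ of height $h$. By Lemma \ref{codim}, $Y\setminus Y^{pr}$ has codimension at least $k$. Hence the groups $\Ext^j(M(E),D)$ with supports in $Y\setminus Y^{pr}$ vanish for $j<k$. So for $j\le k-2$ we may compute $\Ext^j_R(M(E),D)$ on $Y^{pr}$.

By (Q3), $Y^{pr}$ is smooth. Thus $D$ restricts to a line bundle $\mathcal L$ on $Y^{pr}$, placed in degree $0$. Also, $M(E)$ restricts to the vector bundle $\mathcal E$ with $\pi^*\mathcal E=\mathcal O\otimes E$. Hence
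\[
\Ext^j_R(M(E),D)\cong H^j(Y^{pr},\mathcal E^*\otimes\mathcal L),\qquad j\le k-2.
\]
As $X^{pr}\to Y^{pr}$ is a principal bundle, there is a spectral sequence
\[
H^a\bigl(G,\,E^*\otimes H^b(X^{pr},\pi^*\mathcal L)\bigr)\Longrightarrow H^{a+b}(Y^{pr},\mathcal E^*\otimes\mathcal L).
\]
The line bundle $\pi^*\mathcal L$ is trivial, because $X^{pr}$ is open in an affine space. By the hypothesis on the codimension, $L=H^0(X^{pr},\pi^*\mathcal L)$ is a free $S$-module of rank one, and $H^b(X^{pr},\pi^*\mathcal L)=0$ for $0<b\le k-2$. Therefore
\[
H^j(Y^{pr},\mathcal E^*\otimes\mathcal L)\cong H^j(G,E^*\otimes L),\qquad j\le k-2.
\]

All these maps are natural in $E$. They also commute with the action of $K^*$ by scalars, so they respect the gradings. The graded pieces $L_e$ of $L$ are finite-dimensional $G$-modules, and the proposition follows on taking degree $e$.
\end{proof}

\subsection{Proof of Theorem C}

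The map $\beta$ of \S\ref{graph} identifies $S$ with $(S\otimes K[G])^G$ as a graded $R$-module. So, with the modules $E_a$ of \S\ref{regular},
\[
H^i_\m(S)=\varinjlim_aH^i_\m(M(E_a)).
\]
This vanishes for $i>d$. Let $i=d-j$ with $0\le j\le k-2$, and fix a degree $-e$. By Proposition \ref{dual}, the map $H^i_\m(M(E_a))_{-e}\to H^i_\m(M(E_b))_{-e}$ is dual to the restriction map $\Ext^j_G(E_b,L_e)\to\Ext^j_G(E_a,L_e)$. By Lemma \ref{prozero}, it is zero for large $b$. Hence the direct limit is zero.\qed

\begin{rem}
Let $SL_2(K)$ act on $m\ge3$ copies of $K^2$. Then $d=2m-3$, and $X\setminus X^{pr}$ is the nullcone, of codimension $k=m-1$. As $\m S$ has height $m-1=d-k+1$, we have $H^{d-k+1}_\m(S)\ne0$. So the range in Theorem C cannot be enlarged in general.
\end{rem}

\section{Applications}\label{appl}

\subsection{A criterion in terms of weights}

Let $G$ be connected, with maximal torus $T$, and let $X$ be a $G$-module. For a one-parameter subgroup $\lambda$ of $T$, let $n_\lambda(X)$ be the number of weights $\mu$ of $X$ with $\langle\lambda,\mu\rangle<0$, counted with multiplicity. Let $n_\lambda(\mathfrak g)$ be the number of such roots. Consider the condition
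\begin{equation*}
n_\lambda(X)\ge n_\lambda(\mathfrak g)+2\quad\text{for all }\lambda\ne0.\tag{W}
\end{equation*}
It depends only on the root datum of $G$ and the character of $X$.

\begin{lem}\label{weights}
If $(\mathrm W)$ holds, then $X\setminus X^s$ has codimension at least $2$.
\end{lem}

\begin{proof}
Let $X_\lambda$ be the sum of the weight spaces with $\langle\lambda,\mu\rangle\ge0$. By (Q4), $X\setminus X^s$ is the union of the finitely many sets $G\cdot X_\lambda$ with $\lambda\ne0$. The parabolic subgroup defined by $\lambda$ preserves $X_\lambda$ and has codimension $n_\lambda(\mathfrak g)$. Hence $G\cdot X_\lambda$ has codimension at least $n_\lambda(X)-n_\lambda(\mathfrak g)$.
\end{proof}

\begin{cor}\label{simple}
Let $G$ be simple of rank $r$, and let $X$ be a $G$-module with
\[
\dim X-\dim X^T\ge r(\dim G+3).
\]
Then $S$ is not solid over $R$, and $R\subseteq S$ is not pure.
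\end{cor}

\begin{proof}
Let $\lambda\ne0$, and let $\mu$ be a non-zero weight. For $w$ in the Weyl group put $t_w=\langle\lambda,w\mu\rangle/(|\lambda||\mu|)$, using an invariant inner product. The Weyl group acts irreducibly and non-trivially, so $t_w$ has mean $0$ and $t_w^2$ has mean $1/r$. Since $|t_w|\le1$, the mean of $|t_w|$ is at least $1/r$. The mean of $\max(0,-t_w)$ is therefore at least $1/(2r)$. So $t_w<0$ for at least a fraction $1/(2r)$ of all $w$.

Summing over the orbits of weights, we obtain
\[
n_\lambda(X)\ge\frac{\dim G+3}2\ge\frac{\dim G-r}2+2\ge n_\lambda(\mathfrak g)+2.
\]
Now apply Lemma \ref{weights}, Theorem A and Corollary \ref{notpure}.
\end{proof}

\subsection{Examples}\label{examples}

In each of the following cases, $\Hom_R(S,R)=0$ in every positive characteristic.

\medskip\noindent\textbf{Vectors and covectors.} Let $SL_n(K)$ act on $V^{\oplus m}\oplus(V^*)^{\oplus q}$, where $V=K^n$, $n\ge2$ and $m,q>n$. This is the action studied in \cite{ls}. A point is principal if its vectors span $V$ or its covectors span $V^*$. So we may take $k=m+q-2n+2$. Since $d=(m+q)n-n^2+1$, Theorem C gives
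\[
H^i_\m(S)=0\quad\text{for }i>(n-1)(m+q)-n(n-2).
\]

\noindent\textbf{Matrix invariants.} Let $PGL_n(K)$ act by conjugation on $m$-tuples of $n\times n$ matrices, where $m,n\ge2$ and $(m,n)\ne(2,2)$. A tuple with no proper non-zero invariant subspace generates the matrix algebra, and is principal. So Theorem C applies with $k=(m-1)(n-1)$.

\medskip\noindent\textbf{Matrix semi-invariants.} Let $SL_n(K)\times SL_n(K)$ act on $m$-tuples of $n\times n$ matrices by left and right multiplication, where $(m-2)(n-1)\ge2$. A non-stable tuple maps some $j$-dimensional subspace into a $j$-dimensional subspace, with $0<j<n$ (cf.\ \cite{ki}). Such tuples form a set of codimension at least $(m-2)j(n-j)\ge2$.

\medskip\noindent\textbf{Binary forms.} For $SL_2(K)$, condition (W) says that $X$ has at least three negative weights. This holds for binary forms of degree at least $5$.

\medskip\noindent\textbf{Vector invariants.} Let $G\ne1$ be semisimple with $N$ positive roots, and let $V$ be a $G$-module with finite kernel. Then $n_\lambda(V)\ge1$ for all $\lambda\ne0$. So $V^{\oplus m}$ satisfies (W) for $m\ge N+2$.

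\medskip\noindent\textbf{Character varieties.} Let $G\ne1$ be semisimple, acting on $X=G^m$ by conjugation, with $m\ge3$. By (Q4), a non-stable tuple lies in a proper parabolic subgroup. Such tuples form a set of codimension at least $m-1$. The identity tuple is fixed by $G$, so Theorem \ref{main} applies.

\subsection{Representations over $\ZZ$}

Let $G$ now be a split connected reductive group over $\ZZ$, and let $X$ be a $G$-module which is free of finite rank over $\ZZ$. For a ring $A$, write $S_A=A[X]$ and $R_A=S_A^{G_A}$. Let $\mathfrak a$ be the ideal of $S_\ZZ$ generated by the homogeneous invariants of positive degree. We use that $R_\ZZ$ is finitely generated, and that $R_K$ is finite over its subring $R_\ZZ\otimes_\ZZ K$ for every field $K$ (cf.\ \cite{se,fk}).

\begin{thm}\label{integral}
Suppose that $G$ is not a torus and that $X$ satisfies $(\mathrm W)$. Put $d=\dim R_\QQ$.
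\begin{enumerate}
\item Let $\rho:S_\QQ\to R_\QQ$ be any non-zero $R_\QQ$-linear map, for instance the Reynolds operator. For every prime $p$, arbitrarily high powers of $p$ occur in the denominators of the elements of $\rho(S_\ZZ)$.
\item The group $H^d_{\mathfrak a}(S_\ZZ)$ is non-zero and divisible. It is a $\QQ$-vector space if $X\setminus X^{pr}$ has codimension at least $3$ in every positive characteristic.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $p$, and let $K=\overline{\mathbb F}_p$. By Lemma \ref{weights}, which holds in every characteristic, stable points exist over $K$ and over $\CC$. So $R_K$ has dimension $d$, and Theorem A applies over $K$.

(1) Put $A=\ZZ_{(p)}$. If the assertion fails, we can multiply $\rho$ by a power of $p$ so that $\rho(S_A)$ lies in $R_A$ but not in $pR_A$. Reduction modulo $p$ then shows that $S_K$ is solid over $R_\ZZ\otimes_\ZZ K$. By Lemma \ref{finite}, it is solid over $R_K$. This contradicts Theorem A.

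(2) The group is non-zero because $R_\QQ$ is a direct summand of $S_\QQ$. The ideals $\mathfrak aS_K$ and $\m S_K$ have the same radical. In the exact sequence
\[
H^{d-1}_{\mathfrak a}(S_{\mathbb F_p})\longrightarrow H^d_{\mathfrak a}(S_\ZZ)\overset p\longrightarrow H^d_{\mathfrak a}(S_\ZZ)\longrightarrow H^d_{\mathfrak a}(S_{\mathbb F_p}),
\]
the last term vanishes by Theorem A. Under the extra hypothesis, the first term vanishes by Theorem C.
\end{proof}

For ideals of maximal minors, (2) is contained in the results of Lyubeznik, Singh and Walther \cite{lsw}.

\subsection{Irreducible representations of simple groups}

Here we can decide every case in large characteristic. Let $X_\CC$ be a non-trivial irreducible representation of a complex simple group. We quote two results.
\begin{enumerate}
\item[(a)] If $R_\CC$ is a polynomial ring, then $S_\CC$ is a free $R_\CC$-module (cf.\ \cite{kpv,po}).
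\item[(b)] If $R_\CC$ is not a polynomial ring, then $X_\CC$ is $2$-large in the sense of Schwarz; in particular its non-stable locus has codimension at least $2$ (cf.\ \cite{sc}).
\end{enumerate}
They are used only in the next theorem.

\begin{thm}\label{irred}
Let $G$ be split simple over $\ZZ$, and let $X$ be a $G$-module, free over $\ZZ$, with $X_\CC$ irreducible and non-trivial. Let $K$ be algebraically closed of sufficiently large characteristic $p$.
\begin{enumerate}
\item If $R_\CC$ is a polynomial ring, then so is $R_K$, and $S_K$ is free over $R_K$. In particular, $R_K$ is a direct summand of $S_K$.
\item Otherwise $\Hom_{R_K}(S_K,R_K)=0$, and $R_K\subseteq S_K$ is not pure.
\end{enumerate}
\end{thm}

\begin{proof}
By (Q4), the non-stable locus and the nullcone are finite unions of images of maps $G\times X'\to X$, where the $X'$ are sums of weight spaces that do not depend on the field. So they are the fibers of constructible sets over $\Spec\ZZ$, and their dimensions over $K$ agree with those over $\CC$ for large $p$. Assertion (2) now follows from (b), Theorem A and Corollary \ref{notpure}.

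For (1), choose algebraically independent homogeneous generators $f_1,\dots,f_d\in R_\ZZ$ of $R_\CC$. Over $\CC$ their common zero set is the nullcone, and by (a) it has codimension $d$. Also, the generic fiber of $(f_1,\dots,f_d):X\to\mathbb A^d$ is geometrically integral, since $G$ is connected and semisimple. By constructibility, these three properties hold over $K$ for large $p$.

Put $P=K[f_1,\dots,f_d]$. By the first property, $R_K$ is integral over $P$. By the second, the $f_i$ form a regular sequence, so $P$ is a polynomial ring and $S_K$ is free over $P$. By the third, the field of fractions of $P$ is algebraically closed in $K(X)$. Since $P$ is normal, we conclude that $R_K=P$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bms} M. Batavia, A. Maithani and K. Mohana Sundaram, \emph{The arithmetic rank of nullcones of classical invariant rings}, arXiv:2608.29445.

\bibitem{br} A. Broer, \emph{The direct summand property in modular invariant theory}, Transform. Groups \textbf{10} (2005), 5--27.

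\bibitem{bh} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, revised edition, Cambridge University Press, 1998.

\bibitem{fk} V. Franjou and W. van der Kallen, \emph{Power reductivity over an arbitrary base}, Doc. Math., Extra Volume Suslin (2010), 171--195.

\bibitem{ha} M. Hashimoto, \emph{Good filtrations of symmetric algebras and strong $F$-regularity of invariant subrings}, Math. Z. \textbf{236} (2001), 605--623.

\bibitem{ho} M. Hochster, \emph{Solid closure}, Contemp. Math. \textbf{159} (1994), 103--172.

\bibitem{hjps} M. Hochster, J. Jeffries, V. Pandey and A. K. Singh, \emph{When are the natural embeddings of classical invariant rings pure?}, Forum Math. Sigma \textbf{11} (2023), e67.

\bibitem{hr} M. Hochster and J. L. Roberts, \emph{Rings of invariants of reductive groups acting on regular rings are Cohen--Macaulay}, Adv. Math. \textbf{13} (1974), 115--175.

\bibitem{ja} J. C. Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

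\bibitem{kpv} V. G. Kac, V. L. Popov and E. B. Vinberg, \emph{Sur les groupes lin\'eaires alg\'ebriques dont l'alg\`ebre des invariants est libre}, C. R. Acad. Sci. Paris \textbf{283} (1976), 875--878.

\bibitem{ki} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994), 515--530.

\bibitem{ls} V. Lakshmibai and P. Shukla, \emph{Standard monomial bases \& geometric consequences for certain rings of invariants}, arXiv preprint, June 2005.

\bibitem{lsw} G. Lyubeznik, A. K. Singh and U. Walther, \emph{Local cohomology modules supported at determinantal ideals}, J. Eur. Math. Soc. \textbf{18} (2016), 2545--2578.

\bibitem{mfk} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

\bibitem{na} M. Nagata, \emph{Complete reducibility of rational representations of a matric group}, J. Math. Kyoto Univ. \textbf{1} (1961), 87--99.

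\bibitem{ps} C. Peskine and L. Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES \textbf{42} (1973), 47--119.

\bibitem{po} V. L. Popov, \emph{Representations with a free module of covariants}, Funct. Anal. Appl. \textbf{10} (1976), 242--244.

\bibitem{sc} G. W. Schwarz, \emph{Lifting differential operators from orbit spaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{28} (1995), 253--305.

\bibitem{se} C. S. Seshadri, \emph{Geometric reductivity over arbitrary base}, Adv. Math. \textbf{26} (1977), 225--274.

\bibitem{sv} \v S. \v Spenko and M. Van den Bergh, \emph{Non-commutative resolutions of quotient singularities for reductive groups}, Invent. Math. \textbf{210} (2017), 3--67.

\bibitem{su} J. B. Sullivan, \emph{Affine group schemes with integrals}, J. Algebra \textbf{22} (1972), 546--558.

\bibitem{ya} T. Yasuda, \emph{Pure subrings of regular local rings, endomorphism rings and Frobenius morphisms}, J. Algebra \textbf{370} (2012), 15--31.

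\end{thebibliography}

\end{document}
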